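# Amiot's conjecture fails in every dimension $d\ge 3$: how much Calabi–Yau structure is needed?

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $k$ is a field of characteristic $0$, $D=\operatorname{Hom}_k(-,k)$, $d\ge2$ and $n=d+1$. Categories and functors are $k$-linear. Dg algebras are graded homologically, with differential $\partial$. We write $\mathcal C_\Gamma=\operatorname{per}\Gamma/\operatorname{pvd}\Gamma$.

An *Amiot pair* of dimension $d$ consists of:

- a Hom-finite, idempotent complete, algebraic triangulated category $\mathcal C$ with bifunctorial isomorphisms $\mathcal C(X,Y)\cong D\mathcal C(Y,\Sigma^dX)$;
- a basic $d$-cluster-tilting object $T$ of $\mathcal C$.

Amiot's conjecture [A2, Question 2.20] says that, for $d=2$ and $k$ algebraically closed, $\mathcal C$ is the cluster category of a quiver with potential. Its generalisation to all $d$ [KL, §1.3] says that $\mathcal C\simeq\mathcal C_\Pi$ for an $n$-dimensional deformed dg preprojective algebra $\Pi$.

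### Previous results

Keller and Liu [KL, Theorem 6.2.1] proved this under two extra hypotheses: $\mathcal C$ has a pseudo-compact model, and its dg enhancement carries a right $d$-Calabi–Yau structure. Tomonaga [To, Theorem 4.8] removed the first hypothesis. To my knowledge, this is the best general result.

Less is known without the second hypothesis. For $d=2$:

- Keller and Reiten [KR] proved the conjecture when $\operatorname{End}T$ is hereditary.
- Garcia Elsener [Ga] proved that $\operatorname{End}T$ is Jacobian when it is monomial.
- Tomonaga [To] realised $\mathcal C$ by a *twisted* Ginzburg algebra.

The known negative results are in positive characteristic. Ladkani [La] found non-Jacobian examples there. Jasso and Muro [JM] found a particular Calabi–Yau structure in characteristic $2$ which lifts to no enhancement.

### New results

For a dg category $\mathcal A$, let $HC^{(s)}_*(\mathcal A)$ be the homology of the first $s+1$ columns of its $(b,B)$-bicomplex. Thus $HC^{(0)}=HH$ and $\varinjlim HC^{(s)}=HC$.

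A *right $d$-Calabi–Yau structure of order $s$* is a linear form on $HC^{(s)}_{-d}(\mathcal A)$ whose restriction to $HH_{-d}(\mathcal A)$ is non-degenerate. Keller–Liu and Tomonaga assume order $\infty$.

The main result disproves the generalised conjecture for all $d\geq 3$.

**Theorem A.** *Let $d\ge3$ and $s\ge0$. There is an Amiot pair $(\mathcal C,T)$ of dimension $d$, with $T$ indecomposable, such that:*

1. *$\mathcal C$ is not triangle equivalent to $\mathcal C_\Pi$ for any $n$-dimensional deformed dg preprojective algebra $\Pi$. No dg enhancement of $\mathcal C$ carries a right $d$-Calabi–Yau structure.*
2. *$\mathcal C=\mathcal C_\Gamma$ for a smooth connective bimodule $n$-Calabi–Yau dg algebra $\Gamma$. Its canonical enhancement carries a right $d$-Calabi–Yau structure of order $s$.*

So no fixed finite order suffices. An order depending on $\operatorname{End}T$ does suffice, which strengthens the Keller–Liu–Tomonaga theorem.

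**Theorem B.** *Let $(\mathcal C,T)$ be an Amiot pair of dimension $d$ with $(\operatorname{rad}\operatorname{End}T)^L=0$. There is an equivalence $\mathcal C_\Pi\simeq\mathcal C$ with $\Pi\mapsto T$ if and only if some enhancement of $\mathcal C$ carries a right $d$-Calabi–Yau structure of order $(3d+4)L$.*

For $d=2$ we obtain results that need no Calabi–Yau structure at the dg level. Call $\Lambda$ *positively graded* if it admits a grading $\bigoplus_{w\ge0}\Lambda_w$ with $\Lambda_0$ semisimple. The grading need not extend to $\mathcal C$.

**Theorem C.** *Let $k$ be algebraically closed, let $(\mathcal C,T)$ be an Amiot pair of dimension $2$, and put $\Lambda=\operatorname{End}T$.*

1. *If $\Lambda$ is positively graded, it is the completed Jacobian algebra of a quiver with potential.*
2. *$\mathcal C$ is the cluster category of a quiver with potential, with $T$ as canonical object, in each of the following cases:*
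   - *(a) $HC_3(\Lambda)=0$;*
   - *(b) $\Lambda$ is positively graded and self-injective;*
   - *(c) $\Lambda$ is positively graded and $(\mathcal C,T)=(\mathcal C_\Gamma,\Gamma)$ for a smooth connective bimodule $3$-Calabi–Yau dg algebra $\Gamma$.*

Part 1 extends the monomial case, and 2(a) extends the hereditary case. The conjecture for $d=2$ and arbitrary $\Lambda$ is not settled here.

The proof of Theorem A occupies §§3–6. We use circle bundles to make high powers of Connes' operator $S$ non-zero. We convert this into an obstruction that is visible in the triangulated category, and realise it by a deformed Calabi–Yau completion in the sense of Keller [K1]. The commutative analogue that motivated this is the example of Pandharipande and Thomas [PT] of an almost closed 1-form whose zero locus is not a critical locus.

## 2. Quoted results and conventions

**(R1)** [A1; Gu; IY, §5]. Let $\Gamma$ be smooth, connective and bimodule $n$-Calabi–Yau, with $\dim H_0\Gamma<\infty$. Then $\mathcal C_\Gamma$ is Hom-finite, idempotent complete and $d$-Calabi–Yau. The object $\Gamma$ is $d$-cluster-tilting, with endomorphism algebra $H_0\Gamma$.

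**(R2)** [KL, §6.3; To, Theorem 4.8]. The canonical enhancement of a Hom-finite $\mathcal C_\Pi$ carries a right $d$-Calabi–Yau structure. Conversely, if $(\mathcal C,T)$ is an Amiot pair and some enhancement carries such a structure, then $\mathcal C_\Pi\simeq\mathcal C$ with $\Pi\mapsto T$.

If $H_0\Pi$ is local with residue field $k$, then by definition $\Pi=k\langle\!\langle U\rangle\!\rangle$. Here $U$ is finite-dimensional and lies in degrees $0,\dots,n-1$, with $U_{n-1}=kz$, and $\partial z$ is a sum of graded commutators.

**(R3)** [To, cluster Morita theorem and Calabi–Yau correspondence]. Let $\mathcal A$ be an enhancement of an Amiot pair, and let $\Gamma$ be the connective truncation of $\mathcal A(T,T)$. Then $\Gamma$ has a complete minimal model, and $\mathcal A\simeq\operatorname{per}_{dg}\Gamma/\operatorname{pvd}_{dg}\Gamma$. The connecting map $DHH_{-n}(\operatorname{pvd}_{dg}\Gamma)\to DHH_{-d}(\mathcal A)$ preserves non-degeneracy.

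### Cyclic homology

Our reference is [Lo]. We use Connes' exact sequence
$$HC_{q-1}\xrightarrow{B}HH_q\xrightarrow{I}HC_q\xrightarrow{S}HC_{q-2}\xrightarrow{B}HH_{q-1}.$$

Let $A=k\oplus\mathfrak m$ be augmented. Its reduced cyclic homology $HC_*(\mathfrak m)$ is computed by Connes' complex $C^\lambda(\mathfrak m)$. It is also computed by the cyclic bicomplex, whose columns are alternately $(\mathfrak m^{\otimes\bullet+1},b)$ and $(\mathfrak m^{\otimes\bullet+1},-b')$.

Columns $0$ and $1$ form the reduced Hochschild complex, and $S$ deletes them. Column $1$ is the bar complex, and projection onto it induces the natural map
$$\epsilon:HH_q(A)\to HH_q(A,k)=\operatorname{Tor}^A_q(k,k)\qquad(q>0).$$
Hence $\epsilon B$ is induced by the cyclic norm map $\mathcal N$ from column $2$ to column $1$.

For a mixed complex $C$, say that a Hochschild class has *order $s$* if it is the constant term of a cycle of $(C[u]/u^{s+1},\,b+uB)$. Up to a shift, this complex is the kernel of the chain map $S^{s+1}$. This gives:

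**(2.1)** If $S^{s+1}c=0$, then $S^sc=I\eta$ for some $\eta$ of order $s$. Conversely, if $\eta$ has order $s$, then $I\eta\in\operatorname{im}S^s$.

The next lemma is Goodwillie's nilpotence argument [Go].

**Lemma 2.2.** *Let $A=F^0\supset F^1\supset\cdots$ be a multiplicative filtration by dg ideals. Write $HC_*(F^j)$ for the homology of the $j$-th step of the induced filtration of the cyclic complex.*

1. *$S^i$ maps $HC_*(F^1)$ into the image of $HC_*(F^{i+1})$.*
2. *If $A$ is non-negatively graded and $HC^{\rm rel}$ denotes relative cyclic homology for $A\to H_0A$, then $S^i:HC^{\rm rel}_{q+2i}\to HC^{\rm rel}_q$ is zero for $i\ge q$.*

*Proof.* The $j$-th graded piece is the weight $j$ part of the cyclic complex of $\operatorname{gr}A$. Derivations act as zero on the image of $S$ [Go]. Applying this to the Euler derivation gives $S=0$ in each weight $j\ge1$. Part 1 follows by induction.

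For part 2, take the Postnikov filtration $F^j=\tau_{\ge j}A$. Then $HC^{\rm rel}=HC(F^1)$, and the $j$-th step of the cyclic complex lies in degrees $\ge j$. ∎

## 3. High powers of $S$ on nilpotent algebras

**Proposition 3.1.** *Let $e\in\{0,1\}$ and $K\ge1$. There is a finite-dimensional nilpotent algebra $\mathfrak a$ for which $S^K:HC_{2K+e}(\mathfrak a)\to HC_e(\mathfrak a)$ is non-zero.*

We make $S$ act as the Euler class of a circle bundle. Step 4 uses Kontsevich's curvature form and is a version of the parity formula for Chern numbers [MS].

*Proof.* **Step 1: lengths.** Put $r=2K+e$, $\delta=3^{-r}/2$ and $\kappa=\delta/4$. Let $M=\mathbb R^r/N\mathbb Z^r$ for a large integer $N$. Give it the standard triangulation, which cuts each unit cube into $r!$ simplices.

The form $\omega=N^{-1}\sum_{i=1}^K dx_{2i-1}\wedge dx_{2i}$ has integral periods. So there is a simplicial $1$-cochain $\tau$ with values in $\mathbb R/\mathbb Z$ whose coboundary is $\sigma\mapsto\int_\sigma\omega$.

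Each vertex has fewer than $3^r$ neighbours. By adding the coboundary of a $0$-cochain, chosen one vertex at a time, we can arrange that $\tau$ is represented on every oriented edge $(vw)$ by a number
$$\ell(vw)\in[\delta,1-\delta].$$
Then $\ell(vw)+\ell(wv)=1$. The *length* of an edge path is the sum of the numbers $\ell$ along it.

For large $N$, a closed path with at most $2/\delta$ edges lifts to a closed polygon in $\mathbb R^r$. Its length is congruent modulo $\mathbb Z$ to the integral of $\omega$ over a spanning surface, and this integral is $O(1/N)$. Fix $N$ so that all these integrals have absolute value less than $\kappa$. Then:

**(∗)** Every triangle, and every closed path of length at most $2$, has length within $\kappa$ of an integer.

Call a closed path a *turn* if its length is within $\kappa$ of $1$. The two orientations of a triangle have lengths at least $3\delta$ which add up to $3$. So exactly one is a turn. Call that orientation *positive*.

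The vertices of any simplex can be ordered as $v_0,\dots,v_q$ so that $(v_a,v_b,v_c)$ is positive whenever $a<b<c$. To see this, fix $v_0$, put $y_0=0$, and order the other vertices by $y_i=\ell(v_0v_i)$. By (∗), $\ell(v_av_b)$ is within $\kappa$ of $y_b-y_a$ for $a<b$. So $(v_a,v_b,v_c)$ has length within $3\kappa$ of $1$, and it is a turn by (∗). This *positive order* is unique up to cyclic rotation.

**Step 2: the algebra.** Take the quiver whose arrows are the oriented edges of $M$. Let $\mathfrak a$ be its arrow ideal, modulo the paths with more than $2/\delta$ edges and the relations
$$(uv)(vw)=(uw)\qquad\text{for positive triangles }(u,v,w).$$
This algebra is finite-dimensional and nilpotent.

Applying a relation changes the length of a path by less than $\kappa$. By (∗), it preserves the property of being a turn. So the function that is $1$ on turns and $0$ on all other paths defines a trace $\lambda_0$ on $\mathfrak a$.

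The function $\phi(p)=\int_p dx_r$ defines a $\mathbb Z$-grading of $\mathfrak a$ in which turns have degree $0$. Hence $\lambda_1(p,p')=\lambda_0(pp')\phi(p')$ is a cyclic $1$-cocycle.

**Step 3: a cycle.** For a positively ordered simplex $\sigma=(v_0,\dots,v_q)$ with $q\ge1$, put
$$\langle\sigma\rangle=(v_qv_0)\otimes(v_0v_1)\otimes\cdots\otimes(v_{q-1}v_q).$$
For $q\ge2$, the Hochschild face $d_i$ deletes $v_i$. A cyclic rotation has sign $(-1)^q$, both on oriented simplices and in $C^\lambda_q(\mathfrak a)$. So the fundamental cycle $[M]=\sum\varepsilon_\sigma\sigma$ gives a cycle
$$c=\sum\varepsilon_\sigma\langle\sigma\rangle\in C_r^\lambda(\mathfrak a).$$

On $C^\lambda_q$, the operator $S$ is a non-zero multiple of $\sum_{i<j}(-1)^{i+j}d_id_j$ [Lo, Theorem 2.2.7]. For $q\equiv e\pmod 2$, define
$$\mu(\sigma)=1\quad(e=0),\qquad \mu(\sigma)=\sum_i(-1)^{i+1}x_r(v_i)\quad(e=1),$$
using any lift of $\sigma$ to $\mathbb R^r$. On the iterated faces with $q=e$, the value of $\lambda_e$ is $\mu$. Moreover,
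$$\sum_{i<j}(-1)^{i+j}\mu(\sigma\setminus\{v_i,v_j\})=-\lfloor q/2\rfloor\,\mu(\sigma).$$
For $e=0$ this is the identity $\sum_{0\le i<j\le 2a}(-1)^{i+j}=-a$. For $e=1$, apply the same identity to the coefficient of each $x_r(v_l)$, after renumbering the remaining vertices.

Therefore $\lambda_e(S^Kc)$ is a non-zero multiple of the integer $\sum\varepsilon_\sigma\mu(\sigma)$.

**Step 4: this integer is non-zero.** On a positively ordered simplex with barycentric coordinates $s_i$, put
$$\Omega=\sum_{0\le a<b\le q}ds_a\wedge ds_b=\sum_{1\le a<b\le q}ds_a\wedge ds_b.$$
This form is invariant under cyclic rotation and compatible with faces. So it defines a closed piecewise polynomial form on $M$.

On a positive triangle $\sigma$ we have $\int_\sigma\Omega=\frac12$. The coboundary of the real $1$-cochain $\ell-\frac12$ takes the value $\int_\sigma\omega-\frac12$ there. Hence $[\Omega]=[\omega]$.

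The skew-symmetric matrix with all entries above the diagonal equal to $1$ has Pfaffian $1$. For an $r$-simplex it follows that
$$\int_\sigma(dx_r)^e\wedge\Omega^K=\frac{K!}{r!}\,\mu(\sigma).$$
Summing over $M$ gives
$$\frac{K!}{r!}\sum\varepsilon_\sigma\mu(\sigma)=\int_M(dx_r)^e\wedge\omega^K\ne0.\qquad∎$$

## 4. Cyclic functionals on Tor

In §§4–6, a *local algebra* is a finite-dimensional algebra $\Lambda=k\oplus\mathfrak m$ with $\mathfrak m$ nilpotent. Call a linear form $\theta$ on $\operatorname{Tor}^\Lambda_n(k,k)$ *cyclic* if $\theta\epsilon B=0$ on $HC_{n-1}(\Lambda)$. Equivalently, $\theta\epsilon$ factors through $I$.

**Proposition 4.1.** *For all integers $n\ge2$ and $K\ge0$, there are a local algebra $\Lambda$, a cyclic form $\theta$ on $\operatorname{Tor}_n^\Lambda(k,k)$, and a class $\eta\in HH_n(\Lambda)$ of order $K$, such that $\theta\epsilon(\eta)\ne0$.*

*Proof.* **The cases $n=e+2$, with $e\in\{0,1\}$.** By Proposition 3.1, there is $c\in HC_{n+2K}(\mathfrak a)$ with $S^{K+1}c\ne0$.

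The algebra $\mathfrak a$ has a chain of ideals with one-dimensional subquotients. After replacing $\mathfrak a$ by a quotient, we find a one-dimensional ideal $\mathfrak n$ such that $S^{K+1}c$ is non-zero in $HC_e(\mathfrak a)$ but vanishes in $HC_e(\mathfrak a/\mathfrak n)$. Note that $\mathfrak{an}=\mathfrak{na}=0$. Put $\mathfrak m=\mathfrak a/\mathfrak n$ and $\Lambda=k\oplus\mathfrak m$.

Choose a cyclic $e$-cocycle $\lambda$ on $\mathfrak a$ with $\lambda(S^{K+1}c)\ne0$, and a linear projection $\nu:\mathfrak a\to\mathfrak n$. Define a cochain $\chi$ on the entry $\mathfrak a^{\otimes e+1}$ of column $1$ by
$$\chi(a)=\lambda(\nu a)\quad(e=0),\qquad \chi(a,a')=\lambda(\nu a,a')\quad(e=1).$$

Subtract the coboundary of $\chi$ from the $n$-cocycle $\lambda\circ S$. The result $\psi$ equals $\chi b'$ on column $1$, equals $\lambda-\chi\mathcal N$ on column $2$, and vanishes elsewhere. Explicitly:

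| | column $1$ | column $2$ |
|---|---|---|
| $e=0$ | $\lambda(\nu(aa'))$ | $\lambda(a-\nu a)$ |
| $e=1$ | $\lambda(\nu(aa'),a'')$ | $\lambda(a-\nu a,\ a'-\nu a')$ |

For $e=1$ we used two facts. The cocycle identity gives $\lambda(\mathfrak n,\mathfrak a^2)=0$, and skew-symmetry gives $\lambda(\mathfrak n,\mathfrak n)=0$.

All four expressions vanish when one argument lies in $\mathfrak n$. So $\psi$ descends to a cocycle for $\mathfrak m$. Since it vanishes on column $0$, we have $\psi I=\theta\epsilon$ for a form $\theta$ on $\operatorname{Tor}_n^\Lambda(k,k)$, and $\theta$ is cyclic.

By (2.1), the image of $S^Kc$ in $HC_n(\mathfrak m)$ is $I\eta$ for some $\eta$ of order $K$. Then
$$\theta\epsilon(\eta)=\psi(S^Kc)=\lambda(S^{K+1}c)\ne0.$$

**General $n$.** Every $n\ge2$ is a sum of $2$'s and $3$'s. So it suffices to show that solutions $(\Lambda_i,\theta_i,\eta_i)$ in degrees $n_1,n_2$ give a solution in degree $n_1+n_2$.

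A form on Hochschild homology factors through $I$ exactly when it is the constant term of a $k[u]$-linear chain map $(C[u],b+uB)\to k[u]$. This property is preserved by tensor products of mixed complexes. So is the property of having order $K$.

By the Künneth theorem [Lo, §4.3], the shuffle quasi-isomorphism
$$C(\Lambda_1)\otimes C(\Lambda_2)\to C(\Lambda_1\otimes\Lambda_2)$$
extends to a $k[u]$-linear chain map for $b+uB$. It therefore identifies the two Connes sequences. It is also compatible, through $\epsilon$, with the Künneth isomorphism for Tor. Hence $(\Lambda_1\otimes\Lambda_2,\ \theta_1\otimes\theta_2,\ \eta_1\otimes\eta_2)$ is a solution. ∎

## 5. An obstruction visible in the triangulated category

**Proposition 5.1.** *Let $\Gamma=k\langle U\rangle$ be an augmented dg algebra, with $U$ finite-dimensional in degrees $0,\dots,n-1$. Suppose that $\Gamma$ is bimodule $n$-Calabi–Yau and that $\Lambda=H_0\Gamma$ is a local algebra. If some enhancement of $\mathcal C_\Gamma$ carries a right $d$-Calabi–Yau structure, then every cyclic form vanishes on the image of*
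$$\operatorname{Tor}^\Gamma_n(k,k)\to\operatorname{Tor}_n^\Lambda(k,k).$$

*Proof.* By (R1) and (R2), we may identify $(\mathcal C_\Gamma,\Gamma)$ with $(\mathcal C_\Pi,\Pi)$ for some $\Pi=k\langle\!\langle U'\rangle\!\rangle$. Call this pair $(\mathcal C,T)$. This also identifies $H_0\Pi$ with $\Lambda$.

**Step 1: the image for $\Gamma$ is contained in the image for $\Pi$.** The module $P=\operatorname{cone}(U\otimes\Gamma\to\Gamma)$ is a finite semi-free resolution of $k$, with generators in degrees $0,\dots,n$. Let $P_{<i}$ be the dg submodule generated in degrees $<i$, and put $Y_i=\Sigma^{-i}(P/P_{<i})$. We obtain triangles
$$Y_{i+1}\to T_i\to Y_i\to\Sigma Y_{i+1},\qquad T_i\in\operatorname{add}T,\qquad Y_{n+1}=0.$$
In $\mathcal C$ we have $Y_0=0$, so $Y_1=T_0=T$.

Up to signs, the complex $G=\mathcal C(T,T_\bullet)$ is $P\otimes_\Gamma\Lambda$. It has $H_0G=k$. The map on Tor is obtained by applying $-\otimes^{\mathbf L}_\Lambda k$ to $G\to k$. Let $Y_i',T_i',G'$ be the corresponding objects for $\Pi$.

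Starting from the identity $Y_1\to Y'_1$, we construct a morphism of towers. Given $Y_i\to Y'_i$, we need to lift $T_i\to Y_i'$ to $T'_i$. Completing the morphism of triangles then gives $Y_{i+1}\to Y'_{i+1}$.

- For $i=1$, a lift exists because $G_1\to\Lambda$ and $G_1'\to\Lambda$ both have image $\mathfrak m$.
- For $i\ge2$, the obstruction lies in $\mathcal C(T_i,\Sigma Y'_{i+1})$. The object $\Sigma Y'_{i+1}$ is an iterated extension of objects of $\Sigma^j\operatorname{add}T$ with $1\le j\le n-i\le d-1$. So this group vanishes.

We obtain a chain map $G\to G'$ over $k$, which proves Step 1.

**Step 2: the image for $\Pi$ is contained in $\epsilon B(HC_{n-1}(\Lambda))$.** Let $\bar\Pi$ be the augmentation ideal. Form its Connes complex and its bar complex with completed tensor products. Projection to the first tensor power gives quasi-isomorphisms
$$\widehat C^\lambda(\bar\Pi)\to\bar\Pi/\overline{[\bar\Pi,\bar\Pi]},\qquad \widehat{\operatorname{Bar}}(\bar\Pi)\to\Sigma U'.$$
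Indeed, the word-length filtrations are complete, and on the associated graded complexes this is the standard computation for tensor algebras [Lo, §3.1]. The uncompleted bar complex also projects quasi-isomorphically to $\Sigma U'$, because $\bar\Pi=U'\otimes\Pi$ is semi-free.

Since $\partial z$ is a sum of commutators, $z$ lifts to a cycle $\tilde z$ of $\widehat C^\lambda(\bar\Pi)$. The cycle $\mathcal N\tilde z$ then represents the generator $z$ of $\operatorname{Tor}^\Pi_n(k,k)$. The continuous map $\Pi\to\Lambda$ sends $\tilde z$ to a class $c\in HC_{n-1}(\Lambda)$, and it sends $\mathcal N\tilde z$ to $\epsilon Bc$. ∎

## 6. Proof of Theorem A

Let $n\ge4$ and put $q=n+2s$. Take $(\Lambda,\theta,\eta)$ from Proposition 4.1, with $K=q+s$.

Put $m=n-3\ge1$. Let $E=k\langle V\rangle$ be the dg subalgebra of the cobar–bar resolution of $\Lambda$ generated in degrees $\le m$. Then $V$ is finite-dimensional and $H_0E=\Lambda$. The ideal $J=\ker(E\to\Lambda)$ satisfies $H_iJ=0$ for $i<m$.

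**Step 1: lifting to $E$.** By (2.1), we have $I\eta=S^{q+s}\bar c$ for some $\bar c\in HC_{3q}(\Lambda)$. By Lemma 2.2(2), the boundary of $S^q\bar c$ in $HC^{\rm rel}_{q-1}$ vanishes. So $S^q\bar c$ lifts to a class $c\in HC_q(E)$.

Then $S^sc$ maps to $I\eta$. The class $S^{s+1}c\in HC_{n-2}(E)$ maps to $SI\eta=0$.

**Step 2: $S^{s+1}c$ is the image of a class $\beta\in HH_{n-2}(E,J)$.** Since $n-2=m+1$, it suffices to show that the map
$$C(E,J)=\bigoplus_p J\otimes E^{\otimes p}\longrightarrow\ker\big(C^\lambda(E)\to C^\lambda(\Lambda)\big)$$
is surjective on $H_{m+1}$.

Filter both sides by $p$, and split $E=\Lambda\oplus J$ as a complex. For fixed $p$, the summands with exactly one factor $J$ are mapped isomorphically. All other summands have $p\ge1$ and at least two factors $J$. Their homology therefore lies in total degrees $\ge2m+1\ge m+2$. So the cone of the map has no homology in degrees $\le m+1$, as required.

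**Step 3: the dg algebra $\Gamma$.** Let $P=\operatorname{cone}(E\otimes V\otimes E\to E\otimes E)$ be the standard bimodule resolution of $E$, and put
$$\Theta=\Sigma^{n-1}\operatorname{Hom}_{E^e}(P,E^e).$$
This bimodule is semi-free. It has one generator $t$ of degree $n-1$, and one generator $v^*$ of degree $n-2-|v|$ for each $v$ in a basis of $V$. Its differential satisfies $\partial t=\sum\pm[v,v^*]$.

For every dg bimodule $X$ we have
$$H_j\operatorname{Hom}_{E^e}(\Theta,X)=HH_{n-1+j}(E,X).$$
So $\beta$ is represented by a closed bimodule map $\beta:\Theta\to J$ of degree $-1$. Extend it to a derivation of the tensor algebra that vanishes on $E$. Following [K1], put
$$\Gamma=(T_E\Theta,\ \partial+\beta).$$

The algebra $\Gamma$ is free on the finite-dimensional space $U$ spanned by the $v$, the $v^*$ and $t$. In particular it is smooth.

Since $|v|\le n-3$, all the $v^*$ have positive degree, so $\Gamma_0=E_0$. The requirement $1\le m\le n-3$ is the reason for assuming $d\ge3$. Since $\beta(\Theta)\subset J$, the map $E\to\Lambda$ extends to $\Gamma$. Hence $H_0\Gamma=\Lambda$.

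**Step 4: the fundamental class.** The inclusion $\Theta\to\Gamma$ is a bimodule map whose boundary is $\beta$. So $\beta$ vanishes in $HH_{n-2}(E,\Gamma)$, and hence in $HH_{n-2}(\Gamma)$. Thus $S^{s+1}c=0$ in $HC_{n-2}(\Gamma)$.

By (2.1), we have $S^sc=I\eta_\Gamma$ for a class $\eta_\Gamma\in HH_n(\Gamma)$ of order $s$. Its image in $HH_n(\Lambda)$ differs from $\eta$ by an element of $\operatorname{im}B$. Because $\theta$ is cyclic,
$$\theta\big(\text{image of }\epsilon\eta_\Gamma\big)=\theta\epsilon(\eta)\ne0.\tag{6.1}$$

**Step 5: $\eta_\Gamma$ is non-degenerate.** The space $\operatorname{Tor}^\Gamma(k,k)$ is the homology of $k\oplus\Sigma U$. The differential of this complex is given by the linear part of the differential of $\Gamma$, and the reduced coproduct by the quadratic part. The degree $n$ component is spanned by $t$. By (6.1), $\epsilon\eta_\Gamma$ is a non-zero multiple of $t$.

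Consider the bimodule morphism
$$\Sigma^n\mathbf R\!\operatorname{Hom}_{\Gamma^e}(\Gamma,\Gamma^e)\to\Gamma$$
defined by $\eta_\Gamma$. Applying $k\otimes^{\mathbf L}_{\Gamma^e}-$ gives the cap product with $\epsilon\eta_\Gamma$. Up to a non-zero scalar, this is contraction with the coproduct
$$1\otimes t+t\otimes1+\sum(\pm\, v\otimes v^*\pm v^*\otimes v)+(\text{an element of }V\otimes V).$$
This tensor is non-degenerate, so the cap product is an isomorphism.

The cone $X$ of our morphism is therefore a perfect $\Gamma^e$-module with $k\otimes^{\mathbf L}_{\Gamma^e}X=0$. If $X\neq0$, its lowest non-zero homology $H$ satisfies $k\otimes_{\Lambda^e}H=0$. This is impossible because $\Lambda^e$ is a local algebra. Hence $\Gamma$ is bimodule $n$-Calabi–Yau.

**Step 6: conclusion.** By (R1), $(\mathcal C_\Gamma,\Gamma)$ is an Amiot pair with local endomorphism algebra. By (6.1) and Proposition 5.1, no enhancement of $\mathcal C_\Gamma$ carries a right $d$-Calabi–Yau structure. By (R2), $\mathcal C_\Gamma$ is not triangle equivalent to any $\mathcal C_\Pi$. This proves part 1.

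Let $\mathcal A$ be the canonical enhancement. By [BD, Theorem 3.1] and the localisation theorem [K2], there are morphisms
$$C(\Gamma)\to DC(\operatorname{pvd}_{dg}\Gamma)\to\Sigma DC(\mathcal A)$$
in the derived category of mixed complexes. Both preserve non-degeneracy of Hochschild classes, by [BD] and (R3). They send $\eta_\Gamma$ to a non-degenerate class of order $s$. Such a class is the restriction of a linear form on $HC^{(s)}_{-d}(\mathcal A)$. This proves part 2. ∎

## 7. Proof of Theorem B

Necessity follows from (R2). For sufficiency, put $s=(3d+4)L=(3n+1)L$, and let $\mathcal A$ be an enhancement with a structure of order $s$.

Let $\Gamma$ be the complete model from (R3). Put $\Lambda=H_0\Gamma$ and $l=\Lambda/\operatorname{rad}\Lambda$. Write $\overline{HC}$ for the kernel of the split surjection onto $HC(l)$.

We first show that
$$S^s:\overline{HC}_{n+2s}(\Gamma)\to\overline{HC}_n(\Gamma)\quad\text{is zero.}\tag{7.1}$$
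The radical filtration on the cyclic complex of $\Lambda$ vanishes in degrees $\le3n$ beyond step $(3n+1)(L-1)$. Since $s-n\ge(3n+1)(L-1)$, Lemma 2.2(1) shows that $S^{s-n}x$ vanishes in $HC_{3n}(\Lambda)$ for every $x$ in the source. So $S^{s-n}x$ comes from $HC_{3n}^{\rm rel}$. Lemma 2.2(2) now gives $S^sx=0$.

The same argument, with a suitable power of $S$, works in every degree. So reduced periodic cyclic homology vanishes, and $\overline{HC}_q(\Gamma)\cong HC^-_{q+1}(\Gamma)$ for $q\geq0$.

For $q>0$ we obtain isomorphisms compatible with $S$:
$$DHC_{-q}(\mathcal A)\cong DHC_{-q-1}(\operatorname{pvd}_{dg}\Gamma)\cong HC^-_{q+1}(\Gamma)\cong\overline{HC}_q(\Gamma).$$
The first follows from localisation [K2], since $HC_{<0}(\Gamma)=0$. The second is Koszul duality for mixed complexes [KL, §4.4]. The continuous and ordinary mixed complexes of $\Gamma$ are quasi-isomorphic here, because $H_*\Gamma$ is finite-dimensional in each degree.

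By (7.1), $S^s$ vanishes on $HC_{-d-1}(\mathcal A)$. So every class $y$ in this group comes from $HC^{(s-1)}_{-d-1}(\mathcal A)$. The exact sequence
$$HC^{(s-1)}_{-d-1}\xrightarrow{B}HH_{-d}\to HC^{(s)}_{-d}$$
shows that the given non-degenerate form on $HH_{-d}(\mathcal A)$ kills every $By$. It therefore extends to $HC_{-d}(\mathcal A)$. Now apply (R2). ∎

## 8. Proof of Theorem C

### The minimal model

By Kalck and Yang [KY, Theorem 4.1 and §2], we have $(\mathcal C,T)\simeq(\mathcal C_\Gamma,\Gamma)$ for a minimal complete dg quiver algebra $\Gamma=\widehat T_lV$, where $l=\prod ke_i$. It satisfies $H_j\Gamma=\mathcal C(T,\Sigma^{-j}T)$ for $j\geq0$. There are bifunctorial isomorphisms
$$D\operatorname{Hom}(X,Y)\cong\operatorname{Hom}(Y,\Sigma^3X),\qquad X\in\operatorname{mod}\Lambda,\ Y\in\operatorname{pvd}\Gamma.\tag{8.1}$$
In case (c), we use the minimal model of the given dg algebra, which has the same properties.

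The quadratic part of $\partial$ is dual to the Yoneda product. So (8.1) gives $V=V_0\oplus V_1\oplus V_2$, where $V_2$ has one loop $t_i$ at each vertex. It also shows that, for $t=\sum t_i$, the component of $\partial t$ in $V_0\otimes V_1$ is non-degenerate.

Write $F=\Gamma_0=\widehat{kQ}$, with arrow ideal $\mathfrak m$. Put $\mathfrak r=\partial\Gamma_1\subset\mathfrak m^2$, so that $\Lambda=F/\mathfrak r$. Products and commutator spaces below are understood to be closed.

If $\Lambda$ is positively graded, we conjugate the grading so that $\Lambda_0=l$. We then choose arrows lifting homogeneous elements of $\Lambda$. The arrows have positive weights and $\mathfrak r$ is homogeneous.

We use the following standard observation. If $\sum_a[a,r_a]=0$, then $\sum ar_a$ is invariant under rotation. In characteristic $0$, the $r_a$ are therefore the cyclic derivatives of a potential. This has the following consequence.

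**(8.2)** Suppose that $t'\in\bigoplus e_i\Gamma_2e_i$ has linear part $t$ and that $\partial t'\in[F,\Gamma_1]$. Then $\Gamma$ is a complete Ginzburg algebra.

Indeed, write $\partial t'=\sum[a,a^*]$. By non-degeneracy, the $a$, $a^*$ and $e_it'$ are topological free generators. The equation $\partial^2t'=0$ then gives the potential.

### A Hochschild class

For a finite-dimensional $\Lambda$-bimodule $X$, the complex $X\otimes_{l^e}(l\oplus\Sigma V)$ computes $HH_*(\Gamma,X)$. This is clear for simple bimodules and follows in general by induction on the length. In particular, $HH_4(\Gamma,X)=0$ and $HH_3(\Gamma,-)$ is left exact.

For modules $X,Y$, (8.1) gives natural isomorphisms
$$HH_3(\Gamma,\operatorname{Hom}_k(X,Y))=D\operatorname{Ext}_\Gamma^3(Y,X)\cong\operatorname{Hom}_\Lambda(X,Y).$$
Take $X=\Lambda$ and $Y=D\Lambda$. We see that the left exact functors $HH_3(\Gamma,-)$ and $\operatorname{Hom}_{\Lambda^e}(\Lambda,-)$ agree on injective bimodules. They are therefore isomorphic.

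Let $\eta=\sum u_i\otimes t_i\in HH_3(\Gamma,\Lambda)$ correspond to the identity of $\Lambda$. Its image in each simple quotient of $\Lambda$ is non-zero, so each $u_i\in e_i\Lambda e_i$ is a unit. In case (c), we instead take for $\eta$ the image of the given non-degenerate class in $HH_3(\Gamma)$. It has the same property.

Multiplying each $t_i$ by a lift of $u_i$, we may assume that $\eta=1\otimes t$.

For $j\ge1$, define $\pi:\Gamma_j\to\Lambda\otimes_{l^e}V_j$ by $\pi(pvp')=\overline{p'p}\otimes v$ for $p,p'\in F$, and let $\pi$ vanish on words with two or more letters of positive degree. That $\eta$ is a cycle means that $\pi(\partial t)=0$. Rotating the words in $\partial t$ therefore gives
$$\partial t=\sum_a[a,y_a]+\zeta,\qquad y_a\in\Gamma_1,\quad \zeta\in\mathfrak rV_1.$$
The element $\zeta$ is at least cubic, so the linear parts of the $y_a$ form a basis of $V_1$. Applying $\partial$ gives
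$$\xi:=\sum_a[a,\partial y_a]=-\partial\zeta\in\mathfrak r^2.\tag{8.3}$$

### Proof of 1 and 2(b)

For a cycle $p$ of weight $w>0$, put
$$\rho(p)=\frac1w\sum_{p=p'ap''}\operatorname{wt}(a)\,ap''p',\qquad h_a(p)=\frac1w\sum_{p=p'ap''}\operatorname{wt}(p'')\,p''p'.$$
The arrow $a$ varies in the first sum and is fixed in the second. Summation by parts gives
$$p=\rho(p)+\sum_a[a,h_a(p)].$$
The map $\rho$ kills commutators, so $\xi=\sum[a,h_a(\xi)]$.

Let $f\in e_i\mathfrak re_j$ and $g\in e_j\mathfrak re_i$ be homogeneous. Then $h_a(fg)$ is a linear combination of elements $f''gf'$ and $g''fg'$, where $f'af''$ occurs in $f$ and $g'ag''$ occurs in $g$. Since $f,g\in\mathfrak m^2$, these elements lie in $\mathfrak{mr}+\mathfrak{rm}$.

By (8.3), it follows that $h_a(\xi)=\partial z_a$ for some $z_a\in\mathfrak m\Gamma_1+\Gamma_1\mathfrak m$. The elements $y'_a=y_a-z_a$ have the same linear parts as the $y_a$. So the $\partial y'_a$ generate $\mathfrak r$, and $\sum[a,\partial y'_a]=0$. Hence $\Lambda$ is Jacobian. This proves part 1.

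Suppose also that $\Lambda$ is self-injective. Then $\Sigma^2T\cong T$ [IO, §3], so $H_1\Gamma=\mathcal C(T,\Sigma^{-1}T)=0$. The cycle $\sum[a,y'_a]$ is therefore a boundary $\partial t'$.

Comparing quadratic parts shows that $t'$ has linear part $t_i$ at each non-isolated vertex $i$. At isolated vertices we can simply choose $e_it'=t_i$. Now (8.2) proves 2(b).

### Proof of 2(a) and 2(c)

Let $\bar\eta\in HH_3(\Lambda)$ be the image of $\eta$. We claim that $I\bar\eta=0$. In case (a) this is immediate.

In case (c), the class $\bar\eta$ comes from $HH_3(\Gamma)$. So $BI\bar\eta$ comes from $HH_4(\Gamma)$. The map $HH_4(\Gamma)\to HH_4(\Lambda)$ factors through $HH_4(\Gamma,\Lambda)=0$. Hence $BI\bar\eta=0$, which means that $I\bar\eta\in\operatorname{im}S$. But $S$ vanishes in positive weights, and $HC_3(l)=0$. This proves the claim.

Extend $\Gamma$ to a complete free resolution $R=\widehat T_lV'$ of $\Lambda$ by adjoining finitely many generators in each degree $\ge2$. We use the standard description of cyclic homology by such a resolution [V]:
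$$\overline{HC}_2(\Lambda)=H_2\big(R/(l+[R,R])\big),\qquad HH_3(\Lambda)=H_2(\Lambda\otimes_{l^e}V').$$
In this description, $B$ is induced by the cyclic derivative $\pi$.

Since $\bar\eta\in\operatorname{im}B$, there is $\chi\in\bigoplus e_iR_2e_i$ with $\partial\chi\in[R,R]$ and with $\pi\chi$ homologous to $1\otimes t$. The map $\pi$ is surjective. After adding a boundary to $\chi$, we may therefore assume that $\pi\chi=1\otimes t$. Modulo commutators,
$$\chi=t+\sum_v f_v\,v+\gamma,\qquad v\in V_2',\quad f_v\in\mathfrak r,\quad\gamma\in\Gamma_1\Gamma_1.$$

Write $f_v=\partial x_v$ with $x_v\in\Gamma_1$. Then
$$f_vv=\partial(x_vv)+x_v\,\partial v,$$
and $\partial v\in R_1=\Gamma_1$. So the element $t'=t+\gamma+\sum x_v\,\partial v$ lies in $\Gamma$, has linear part $t$, and satisfies $\partial t'\in[F,\Gamma_1]$. By (8.2), $\Gamma$ is a complete Ginzburg algebra. ∎
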